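# A short proof of Xue's theorem on noncollision singularities in the planar four-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xue proved that the planar four-body problem with masses $1,1,\mu,\mu$ has, for all small $\mu$, Cantor sets of solutions that escape to infinity in finite time without collision, with any prescribed order of trips of the two light bodies. We give a short, self-contained proof that needs no computer. Orbits are parametrized at their close approaches and followed outward. One Gronwall estimate controls all the resulting pieces, and the implicit function theorem joins them.

## 1. Introduction

Identify the plane with $\mathbb C$, and write $a\cdot b=\operatorname{Re}\bar ab$ and $a\times b=\operatorname{Im}\bar ab$. Four bodies with masses $m_1=m_2=1$ and $m_3=m_4=\mu$ move by
$$\ddot Q_i=\sum_{k\ne i}m_kF(Q_i-Q_k),\qquad F(z)=-z/|z|^3,$$
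with center of mass fixed at $0$. Let $H$ be the energy and $J$ the angular momentum.

Fix $\varepsilon_0>0$ and a sequence $\omega=(\omega_n)_{n\ge1}$ of 3s and 4s. As in [X], let $\Sigma_\omega$ be the set of initial conditions for which there are times $0<t_0<t_1<\dots\to t^*<\infty$ such that the solution has no collision on $[0,t^*)$ and:

1. at each $t_n$, both $Q_3$ and $Q_4$ are within $\varepsilon_0$ of $Q_2$;
2. during $[t_{n-1},t_n]$ the *captive* $Q_{7-\omega_n}$ stays within $\varepsilon_0$ of $Q_2$, while the *traveler* $Q_{\omega_n}$ leaves that neighborhood, winds exactly once around $Q_1$, and returns;
3. $\limsup_{t\to t^*}|Q_i|=\limsup_{t\to t^*}|\dot Q_i|=\infty$ for all four bodies.

**Theorem (Xue).** *There is $\mu_*>0$ such that for every $0<\mu<\mu_*$ the following holds. There is a nonempty open set $U\subset\{H=J=0\}$, smoothly foliated by two-dimensional discs, such that for every $\omega$ each leaf $S$ contains a Cantor set of points of $\Sigma_\omega$. In particular $\Sigma_\omega\neq\emptyset$.*

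In [X] the conclusion is worded "$\Sigma_\omega\cap S$ is a Cantor set". This has to be read as above. The proof there constructs a subset of the leaf and does not examine its other points. Moreover, since $t_0$ is unrestricted in the definition, the full intersection $\Sigma_\omega\cap S$ need not be closed. We prove at the end of §7 that on our leaves it never is.

**Previous work.** Painlevé conjectured that noncollision singularities exist for four or more bodies. Mather and McGehee [MM] found finite-time escape on a line, with binary collisions. Xia [Xi] proved the conjecture for five bodies in space, and Gerver [G1] for many bodies in the plane. Gerver [G2] proposed the four-body mechanism used here. Xue and Dolgopyat [XD] realized it with $Q_1,Q_2$ held fixed, and Xue [X] proved the theorem above.

To my knowledge, the 136-page paper [X] is the only previous proof. It expands the derivative of the return map through a product of five $10\times10$ matrices, separates terms of different large orders, and constructs invariant cones, with nondegeneracy conditions checked by computer. Gerver, Huang and Xue [GHX] later found a different four-body mechanism, based on near triple collisions. It concerns different orbits and a residual subset of an open set of masses, and it also uses long derivative estimates and a numerical transversality check.

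**What is new.** The contribution of this paper is the proof, which has three new features.

- In Levi-Civita variables, a variant of Gerver's cycle is multiplication of one complex number by $-i$. Every nondegeneracy condition is checked by hand (§2).
- The return map is never differentiated. We follow orbits outward from each close approach. On the scale of the distance between the heavy bodies, they converge in $C^1$ to straight-line motions. One lemma, applied three times, proves this (§§3–4).
- Aiming at $Q_1$, returning, and synchronizing the light bodies together form one application of the implicit function theorem (§5).

The acceleration mechanism, and the correction of the ellipse by varying the encounters, are Gerver's [G2]. Iterating two-dimensional discs, and branching on the number of revolutions of the captive, come from [XD, X]. Treating near collisions by boundary value problems is in the spirit of Shilnikov [S] and of the work on collision chains [BM, B]. No result of these papers is used.

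**Conventions.** A *similarity* rotates the plane and multiplies velocities by some $\lambda>0$, lengths by $\lambda^{-2}$ and times by $\lambda^{-3}$. It preserves the equations and the set $\{H=J=0\}$. We may therefore take $\varepsilon_0=3$.

A large parameter $\chi$ measures the distance between $Q_1$ and $Q_2$. Put $\epsilon=\mu+1/\chi$. The notation $A\approx B$ means that $A-B\to0$ as $\epsilon\to0$, **in $C^1$** with respect to the parameters of the family considered. These parameters always range over fixed compact sets. The letters $C$ and $\kappa$ denote large and small positive constants independent of $\mu$ and $\chi$.

## 2. The model

### 2.1. Kepler orbits

For the equation $\ddot z=kF(z)+f$, make the Levi-Civita substitution
$$z=\zeta^2,\qquad p=\bar\zeta\dot z,\qquad E=\tfrac12|\dot z|^2-k/|z|,\qquad dt=2|\zeta|^2ds.$$
Then $|p|^2=2k+2E|\zeta|^2$, $\;z\times\dot z=\zeta\times p$, and
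$$\zeta_s=p,\qquad p_s=2E\zeta+2|\zeta|^2\bar\zeta f,\qquad E_s=2(\zeta p)\cdot f. \tag{1}$$
These equations are regular at collision. Now let $f=0$.

*Hyperbolas.* Let $\nu^-\ne\nu^+$ have the same modulus $w$. Choose $\alpha_\pm$ with $\alpha_\pm^2=\pm\nu^\pm$ and $\alpha_+\cdot\alpha_->0$. Then
$$\zeta(s)=\rho\,(\alpha_+e^{ws}-\alpha_-e^{-ws}),\qquad 2w^2\rho^2\,\alpha_+\cdot\alpha_-=k, \tag{2}$$
is an orbit with velocity tending to $\nu^\pm$ as $t\to\pm\infty$ and with pericenter at $s=t=0$. It depends smoothly on $\nu^\pm$ and $k$. It is a collision orbit exactly when $\nu^+=-\nu^-$.

*Ellipses.* Let $k=1$ and $2E=-w^2$. Write $\zeta=\xi+i\eta$ and $p=P_1+iP_2$, and put
$$a=P_1+iw\xi,\qquad b=P_2+iw\eta .$$
Then $|a|^2+|b|^2=2$, so $|z|\le2/w^2$. Both $a$ and $b$ evolve by the factor $e^{iws}$. Hence the *shape* $\sigma=b/a$ is constant, and $I=(w,\sigma)$ determines the oriented orbit. If $\sigma$ is neither real nor $\pm i$, the orbit is a noncircular ellipse. Near such an orbit, $I$ and the mean anomaly $\ell$ are smooth coordinates, and $\dot\ell=w^3$.

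### 2.2. An accelerating cycle

A *model encounter* is a motion of two Kepler particles, with $k=1$, that collide elastically at a point $z_0$ at time $0$. Both before and after the collision, one particle is on an ellipse (the captive) and one is on a hyperbola (the traveler). Let $g^\pm$ and $h^\pm$ be the velocities of the captive and the traveler at time $\pm0$. Conservation of momentum and energy reads
$$g^+=g^-+h^--h^+,\qquad (h^+-h^-)\cdot(h^+-g^-)=0. \tag{3}$$
Let $I=(w,\sigma)$ and $I^+=(w^+,\sigma^+)$ be the ellipses before and after. Let $v$ and $u$ be the traveler's velocities at $t=-\infty$ and $t=+\infty$, and let $L^\pm$ be its angular momenta. By conservation of energy,
$$(w^+)^2=w^2+|u|^2-|v|^2. \tag{4}$$

Think of $Q_1$ as lying far out on the positive real axis. For $j\in\mathbb Z/4$ put
$$\sigma_j=(-i)^j(i-2),\qquad \lambda_j=2\ \ (j\text{ even}),\qquad \lambda_j=1\ \ (j\text{ odd}).$$

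**Lemma 1.** *For each $j$ there is a smooth family of model encounters, called of type $j$, indexed by all $(I,v,u)$ near $((1,\sigma_j),-1,\lambda_j)$, with the following properties.*

*(a) $L^\pm<0$, $\;h^+\ne h^-$, $\;h^+\neq g^-$, and the particles meet only at $t=0$.*

*(b) Let $\Gamma_j(\sigma,\lambda)$ be the value of $\sigma^+$ when $w=1$, $v=-1$, $u=\lambda>0$. There are smooth real functions $\Lambda_j$, with $\Lambda_j(\sigma_j)=\lambda_j$, such that $\gamma_j(\sigma)=\Gamma_j(\sigma,\Lambda_j(\sigma))$ sends $\sigma_j$ to $\sigma_{j+1}$, and $\gamma_2\circ\gamma_1$ has zero derivative at $\sigma_1$.*

*Proof.* Write $z_0=\zeta^2$ with $\zeta=\xi+i\eta$. Let $P,P^+,p^\pm$ be $g^-,g^+,h^\pm$ multiplied by $\bar\zeta$. Subscripts 1 and 2 denote real and imaginary parts. The traveler has $v=-1$ and $u=\lambda$ if
$$p^-=\sqrt{2+\xi^2}+i\eta,\qquad p^+=\sqrt{2+\lambda^2\xi^2}-i\lambda\eta,$$
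because by (1) the imaginary part of $\zeta(s)$ then decays in the relevant time direction. Rotating and rescaling these formulas gives $p^\pm$ as smooth functions of $\zeta$ and of all nearby $v,u$.

It remains to choose the point on the ellipse $I$ so that (3) holds. Let $w=1$, $v=-1$, $u=\lambda$, and put $\Delta=p_1^+-p_1^-$. Then (3) becomes
$$\Delta\,(p_1^+-P_1)+(1+\lambda)\,\eta\,(\lambda\eta+P_2)=0. \tag{5}$$
The new ellipse has $w^+=\lambda$ and
$$a^+=P_1-\Delta+i\lambda\xi,\qquad b^+=P_2+(1+\lambda)\eta+i\lambda\eta. \tag{6}$$

Take $\sigma=\sigma_j$ and $\lambda=\lambda_j$, so that $|a|^2=1/3$. Choose the phase on the ellipse so that $b=\eta(i-\lambda)$ with $\eta>0$. For even $j$ this gives $a=\pm\eta$, so $\xi=0$. For odd $j$ it gives $a=\pm\eta(1+3i)/5$, so $\xi\ne0$, but then $\lambda=1$. In both cases
$$\lambda\xi=\xi,\qquad \Delta=0,\qquad P_2=-\lambda\eta.$$
So (5) holds, and (6) gives $a^+=a$ and $b^+=-ib$. Thus $\sigma^+=\sigma_{j+1}$.

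Along the ellipse, $\eta_s=P_2$ and $(P_2)_s=-\eta$, and at our point $\Delta_s=0$. The $s$-derivative of the left side of (5) is therefore $-(1+\lambda)(1+\lambda^2)\eta^2\ne0$. The implicit function theorem gives the family.

(a) These properties are open. For the last one, this is because the relative velocity at $t=0$ is nonzero and the traveler is far away for large $|t|$. So we check them at the base point.

There $p_1^-=p_1^+=:p_1\ge\sqrt2$, while $|P_1|+2|\xi|\le\sqrt{5/3}$ and $\lambda|P_1|\le2/\sqrt3$. Both bounds are less than $\sqrt2$. We have $p_2^+\ne p_2^-$ and $p_1^+\ne P_1$, so $h^+\ne h^-,g^-$. If $K^\pm$ are the angular momenta of the captive, then
$$L^\pm=-\eta(p_1\pm\xi),\qquad K^\pm=-\eta(P_1\mp\xi),$$
$$P\times p^-=\eta(P_1+\lambda p_1)>0,\qquad P^+\times p^+=-\eta(p_1+\lambda P_1)<0 .$$
The first line gives $L^\pm<0$ and $|L^\pm|>|K^\pm|$. The second shows that each half-hyperbola, followed away from $z_0$, leaves the corresponding oriented ellipse transversally on its right side.

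Fix one of the two time directions. On each conic, $1/|z|$ is a trigonometric polynomial of degree one in $\arg z$. The difference of the two polynomials has a simple zero at $z_0$, hence exactly one other zero. So the part of the full hyperbola inside the ellipse is a single arc with one end at $z_0$, and a second meeting could occur only at its other end.

If the ellipse runs counterclockwise, its right side is the outside, so our half-hyperbola does not contain this arc. If it runs clockwise, both particles turn the same way. Between the two ends of the arc, the traveler then sweeps a smaller area than the captive, at a larger areal velocity. So it takes less time, and there is no second meeting.

(b) Take $\Lambda_0$ and $\Lambda_3$ constant.

Let $j=1$. From (6) and $(\lambda^2-1)\xi^2=\Delta(2p_1^+-\Delta)$ we get
$$|a^+|^2-|a|^2=2\Delta(p_1^+-P_1).$$
At the base point, with $\sigma$ fixed, this gives $\partial_\lambda|a^+|^2=2\xi^2(p_1-P_1)/p_1>0$. Since $|\sigma^+|^2=2/|a^+|^2-1$, we can choose $\Lambda_1$ so that $|\gamma_1|\equiv\sqrt5$.

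Let $j=2$. Here $\Delta=O(\xi^2)$ vanishes to second order. So, to first order, (5) and (6) give $b=\eta(i-\lambda)$, $\;b^+=-ib$ and $a^+=P_1+2i\xi$. At the base point, therefore,
$$\mathrm d|\sigma^+|=\mathrm d|\sigma|,\qquad \mathrm d\arg\sigma^+=\mathrm d\arg b-2\,\mathrm d\arg a=2\,\mathrm d\arg\sigma-\tfrac15\,\mathrm d\lambda .$$
Take $\Lambda_2(\sigma)=2+10\arg(\sigma/\sigma_2)$. Then the derivative of $\gamma_2$ at $\sigma_2$ annihilates the tangent to the circle $|\sigma|=\sqrt5$. This circle contains the image of $\gamma_1$. ∎

By local uniqueness, each family commutes with similarities close to the identity. We also use its copy with all velocities doubled.

## 3. The basic estimate

Consider a system with a parameter $\theta$,
$$\dot X=\Omega(V)+G_1(X,V,\theta),\qquad \dot V=G_2(X,V,\theta),$$
where $\Omega$ is fixed and smooth and $G=(G_1,G_2)$ depends on $\mu,\chi$. Let $V_\infty(\theta)$ be smooth, and let $T\to\infty$ as $\epsilon\to0$. The *tube* is the region
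$$|V-V_\infty|\le\kappa,\qquad |X-t\,\Omega(V_\infty)|\le\kappa t,\qquad C\le t\le T.$$

**Lemma 2.** *Suppose that in the tube*
$$|G|+|\partial_VG|+|\partial_\theta G|+t\,|\partial_XG|\le Ct^{-3/2}. \tag{7}$$
*Let $(X,V)(t,\theta)$ be solutions such that $(X,V)(t)\approx(X_0,V_0)(t)$ for each large fixed $t$. Suppose that $V_0(t)\to V_\infty$ and $X_0(t)/t\to\Omega(V_\infty)$ as $t\to\infty$, uniformly in $\theta$.*

*Then there is a constant $t'$ such that, for small $\epsilon$, the solutions stay in the tube on $[t',T]$ and satisfy $X(t)=t\,\Omega(V_\infty)+o(T)$ there. Moreover, as functions of $\theta$ and $\tau\in[\frac12,1]$,*
$$V(\tau T)\approx V_\infty,\qquad X(\tau T)/T\approx\tau\,\Omega(V_\infty).$$

*Proof.* While the solution stays in the tube, $|V(t)-V(t')|\le C/\sqrt{t'}$. Integrating the equation for $X$, we see that for $t'$ large and then $\epsilon$ small, the solution stays in the tube with $\kappa/2$ in place of $\kappa$. So it does not leave before time $T$.

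Put
$$N(t)=1+|\partial_\theta V|+|\partial_\theta X|/t,\qquad A(t)=N(t')+\int_{t'}^tN(s)s^{-3/2}\,ds.$$
By (7), the total $\theta$-derivative of $G$ along the solutions is $O(Nt^{-3/2})$. Integration gives first $|\partial_\theta V|\le CA(t)$ and then $|\partial_\theta X|\le CtA(t)$. So $N\le CA$, and Gronwall's inequality bounds $N$ uniformly.

It follows that $\|G\|_{C^1}\le Ct^{-3/2}$ along the solutions. Hence
$$\|V(t)-V(s)\|_{C^1}\le Cs^{-1/2}\qquad(t'\le s\le t\le T).$$
Letting $\epsilon\to0$ and then $t\to\infty$ gives $\|V_0(s)-V_\infty\|_{C^1}\le Cs^{-1/2}$. So for each fixed $s$,
$$\sup_{s\le t\le T}\|V(t)-V_\infty\|_{C^1}\le Cs^{-1/2}+o(1).$$
The same bound holds for $\dot X-\Omega(V_\infty)$. Since $s$ is arbitrary, integration gives the claims for the values and their $\theta$-derivatives. The $\tau$-derivatives are $TG_2=O(T^{-1/2})$ and $\dot X=\Omega(V_\infty)+o(1)$. ∎

The lemma applies equally in backward time.

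## 4. Two families of orbit segments

Let $Q_{\rm t}$ be the traveler, $Q_{\rm c}$ the captive, and $B$ the center of mass of $Q_2$ and $Q_{\rm c}$. Put
$$x=Q_{\rm t}-B,\qquad y=Q_{\rm t}-Q_1,\qquad d=Q_1-B=x-y,$$
$$d_*=d+\frac{\mu y}{1+\mu},\qquad q=\frac{Q_{\rm c}-Q_2}{(1+\mu)^{1/3}}.$$
Thus $d_*$ joins $B$ to the center of mass of $Q_1$ and $Q_{\rm t}$. Define the following functions of $z$ and $q$:
$$\tilde F(z)=\frac{F(z+B-Q_2)+\mu F(z+B-Q_{\rm c})}{1+\mu},\qquad \mathcal T(z)=\frac{F(z+B-Q_2)-F(z+B-Q_{\rm c})}{(1+\mu)^{1/3}}.$$
Newton's equations give
$$\begin{aligned}\ddot x&=(1+2\mu)\tilde F(x)+F(y)+\tilde F(d),& \ddot d_*&=2\tilde F(d)+2\mu\tilde F(x),\\ \ddot y&=(1+\mu)\big[F(y)+\tilde F(x)-\tilde F(d)\big],\qquad& \ddot q&=F(q)+\mu\mathcal T(x)+\mathcal T(d).\end{aligned} \tag{8}$$
For bounded $q$ and large $|z|$, the mean value theorem gives
$$\tilde F-F=O(\mu|z|^{-3}),\qquad \mathcal T=O(|z|^{-3}). \tag{9}$$
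The $q$-derivatives obey the same bounds, and a $z$-derivative gains a factor $|z|^{-1}$.

Let $(I,\ell)$ be the Kepler coordinates of $(q,\dot q)$, with $\ell$ lifted to $\mathbb R$. Then $\dot I$ and $\dot\ell-w^3$ are linear in $\mu\mathcal T(x)+\mathcal T(d)$, with coefficients smooth in $(I,\ell)$ and periodic in $\ell$. The vector
$$\mathcal S=(x/\chi,\ d/\chi,\ \ell/\chi;\ \dot x,\ \dot d,\ I)\in\mathbb R^{12}$$
determines the state of the four bodies.

### 4.1. Encounters of the light bodies

Fix a type $j$, and decide which light body is the traveler before the encounter and which after. An *encounter datum* is a pair
$$(u,c),\qquad c=(I,v,D,W)\in\mathbb R^9,\qquad D,W\in\mathbb C.$$
It ranges over a small ball around $u=\lambda\lambda_j$, $\;c=((\lambda,\sigma_j),-\lambda,1,0)$, where $\lambda$ is 1 or 2. For $\lambda=1$ we call this central value $c_j$.

Take the model encounter with data $(I,v,u)$. Let $r$ be the position of the incoming traveler relative to the other light body. In the model, $\dot r$ jumps from $\nu^-=h^--g^-$ to $\nu^+=\pm(h^+-g^+)$, with the minus sign if the bodies exchange roles. By (3) and Lemma 1(a), $|\nu^+|=|\nu^-|$ and $\nu^+\ne\pm\nu^-$. So (2), with $k=2$, gives a collision-free hyperbola $R$ with these asymptotic velocities.

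The *encounter state* of $(u,c)$ is the following initial condition for the four-body problem:

- $r=\mu R(0)$ and $\dot r=\dot R(0)$;
- relative to $Q_2$, the midpoint of the light bodies has position $z_0$ and velocity $(g^-+h^-)/2$;
- relative to the center of mass of the other three bodies, $Q_1$ has position $\chi D$ and velocity $W$.

This construction commutes with similarities. The datum can be recovered smoothly from the state: the pair $(r/\mu,\dot r)$ determines $\nu^\pm$, and the midpoint then determines $z_0,g^\pm,h^\pm$.

**Proposition 3.** *For small $\epsilon$, the solution through an encounter state has no collision for $|t|\le\chi/4$. On this interval $|r|$ attains its minimum only at $t=0$, where $(|r|^2)^{\cdot\cdot}>0$. As functions of $(u,c)$,*
$$\mathcal S^+:=\mathcal S(\chi/4)\approx\big(\tfrac14u,\ D+\tfrac14W,\ \tfrac14(w^+)^3;\ u,\ W,\ I^+\big),$$
$$\mathcal S^-:=\mathcal S(-\chi/4)\approx\big(-\tfrac14v,\ D-\tfrac14W,\ -\tfrac14w^3;\ v,\ W,\ I\big).$$
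*Here the lifts of $\ell$ are chosen bounded at $t=\pm1$ and continuous in $(u,c)$.*

*Proof.* We treat $t>0$; negative times are the same. Let $Z$ consist of the position and velocity of the midpoint relative to $Q_2$, the vector $Q_1-Q_2-\chi D$, and its velocity. Then $Z(0)\approx Z_0=(z_0,\frac12(g^-+h^-),0,W)$. The equations have the form
$$\ddot r=2\mu F(r)+f_1(r,Z,D),\qquad \dot Z=f_2(r,Z,D).$$
On bounded sets where the light bodies stay away from $Q_2$, the functions $f_1,f_2$ converge in $C^2$ as $\epsilon\to0$. Without the term $2\mu F(r)$, the limit system describes two independent Kepler particles and a free body $Q_1$. Call its solution with initial value $(r,\dot r,Z)=(0,\nu^+,Z_0)$ the *reference motion*. In it the light bodies follow the model encounter.

*Step 1: $t\le\mu^{1/3}$.* Use the time $\hat t=t/\mu$, and put $X=r/\mu$, $\;V=(\dot r,Z)$, $\;\Omega(V)=\dot r$ and $T=\mu^{-2/3}$. Then $G_1=0$ and $G_2=(2F(X)+\mu f_1,\ \mu f_2)$. On bounded intervals of $\hat t$, the solution converges in $C^1$ to $(R,\dot R,Z_0)$. Since $\mu\le\hat t^{-3/2}$ for $\hat t\le T$, condition (7) holds with $V_\infty=(\nu^+,Z_0)$. By Lemma 2, at $t=\mu^{1/3}$ we have
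$$r/t\approx\nu^+,\qquad \dot r\approx\nu^+,\qquad Z\approx Z_0 .$$

*Step 2: from $\mu^{1/3}$ to any fixed time.* By Lemma 1(a), the reference motion has $|r|\ge2\kappa t$ on this interval. As long as the true solution has $|r|\ge\kappa t$, the term $2\mu F(r)$ and its $r$-derivative have time integral at most
$$C\int_{\mu^{1/3}}^\infty\mu\,t^{-3}\,dt=O(\mu^{1/3}).$$
By Gronwall's inequality, applied to the equation and to its variational equation, the solution stays $o(1)$-close in $C^1$ to the reference motion. Integrating $\dot r$ shows that the two values of $r$ differ by $o(t)$. So the bound $|r|\ge\kappa t$ persists, and we have $C^1$ convergence at every fixed $t>0$.

*Step 3: up to $T=\chi/4$.* Put
$$X=(x,\ d-\chi D,\ \ell),\qquad V=(\dot x,\dot d,I),\qquad \Omega(V)=(\dot x,\dot d,w^3),\qquad V_\infty=(u,W,I^+).$$
In the tube, $|x|\ge\kappa t$ and $|y|,|d|\ge\kappa\chi$. By (8) and (9), $G$ and $\partial_VG$ are $O(t^{-2})$, and $\partial_XG=O(t^{-3})$. The only parameter that occurs in $G$ is $D$, and $\partial_DG=\chi\,O(\chi^{-3})$. So Lemma 2 applies and gives the formula for $\mathcal S^+$.

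The three steps also give $|r|\ge\kappa|t|$ for $C\mu\le|t|\le\chi/4$, while $|r(0)|=O(\mu)$. So any minimum of $|r|$ lies in an interval $|t|=O(\mu)$. There $(|r|^2)^{\cdot\cdot}>0$ by Step 1, since $(|R|^2)^{\cdot\cdot}=2|\nu^+|^2+4/|R|$. Finally, $r\cdot\dot r=0$ at $t=0$. ∎

### 4.2. Bounces at $Q_1$

A *bounce datum* is
$$\beta=(\nu^-,\nu^+,\tilde D,\tilde W,\tilde I,\phi),\qquad |\nu^-|=|\nu^+|,$$
close to $(\lambda_j,-\lambda_j,1,0,(\lambda_j,\sigma_{j+1}),\lambda_j^2)$. It has 11 free real components. It defines an initial state as follows. Take $y=\zeta^2$, with $(\zeta,p,E)$ given by (2) at $s=0$ for $k=1+\mu$. Put
$$d_*=\chi\tilde D,\qquad \dot d_*=\tilde W,\qquad I=\tilde I=(\tilde w,\tilde\sigma),\qquad \ell=\chi\phi .$$
For now we allow a collision $y=0$ and continue through it by (1).

**Proposition 4.** *For small $\epsilon$, this solution exists for $\lambda_j|t|\le0.8\chi$, with no other kind of collision. As a function of $\beta$ and $\tau$, for $0.4\le\pm\lambda_j\tau\le0.8$,*
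$$\mathcal B(\beta,\tau):=\mathcal S(\tau\chi)\approx\big(\tilde D+\tau(\tilde W+\nu^\pm),\ \tilde D+\tau\tilde W,\ \phi+\tau\tilde w^3;\ \tilde W+\nu^\pm,\ \tilde W,\ \tilde I\big).$$

*Proof.* Put
$$X=(y,\ d_*-\chi\tilde D,\ \ell-\chi\phi),\qquad V=(\dot y,\dot d_*,I),\qquad \Omega(V)=(\dot y,\dot d_*,w^3).$$
Suppose that $\operatorname{Re}x$ and $\operatorname{Re}d$ are at least $\chi/10$. By (8) and (9), every term of $G$ other than $(1+\mu)F(y)$ is $O(\chi^{-2})$, together with its $V$-derivatives. The $X$-derivatives of these terms are $O(\chi^{-3})$, so their $\beta$-derivatives are $O(\chi^{-2})$.

Now write $y$ in the regular variables (1). On bounded $s$-intervals the solution converges in $C^1$ to the hyperbola (2) with $k=1$, the other components of $V$ being constant. In the limit, $dt/ds>0$ for $s\ne0$. So $(X,V)(t)$ converges in $C^1$ for each fixed $t\neq0$.

Apply Lemma 2 in both time directions, with $V_\infty=(\nu^\pm,\tilde W,\tilde I)$ and $T=0.8\chi/\lambda_j$. The assumed bounds on $x$ and $d$ hold in the tubes. The formula follows from $x=d_*+y/(1+\mu)$ and $d=x-y$. ∎

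## 5. One trip

We join an encounter $(u,c)$ of type $j$, with $c$ near $c_j$, to a bounce, and the bounce to an encounter $(u',c')$ of type $j+1$. Here $c'=(I',v',D',W')$ is near $((\lambda_j,\sigma_{j+1}),-\lambda_j,1,0)$, and $u'$ is near $\lambda_j\lambda_{j+1}=2$. The outgoing traveler of the first encounter is the incoming traveler of the second. The outgoing traveler of the second may be either light body.

We prescribe $c$, $u'$ and a real number $\Theta$, and solve for everything else. The integer $\chi\Theta/2\pi$ will count the revolutions of the captive.

**Proposition 5.** *There are $\delta>0$ and a neighborhood of $(c_j,2\lambda_j^2)$ with the following property. For small $\epsilon$, for $(c,\Theta)$ in this neighborhood and for $|u'-2|\le3\delta$, there are functions*
$$u=\mathbf u_\epsilon(c,\Theta,u')\approx\mathbf u_0(c,\Theta),\qquad c'=\mathbf c_\epsilon(c,\Theta,u')\approx\mathbf c_0(c,\Theta). \tag{10}$$
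*Their limits do not depend on $u'$. They are determined, along with two times $T_1,T_2$, by*
$$T_1u=D+T_1W=-T_2v',\qquad |v'-W|=|u-W|,\qquad (T_1+T_2)(w^+)^3=\Theta, \tag{11}$$
$$I'=I^+,\qquad D'=D+(T_1+T_2)W,\qquad W'=W. \tag{12}$$
*Suppose that $\chi\Theta\in2\pi\mathbb Z$ and that the encounter state of $(u,c)$ has $J=0$. Then the solution from that state reaches the encounter state of $(u',c')$ at time $\chi(T_1+T_2+o(1))$. It has no collision on the way, and the traveler winds exactly once around $Q_1$.*

*Proof.* **Matching.** Consider the 24 equations
$$\mathcal S^+(u,c)=\mathcal B(\beta,\tfrac14-T_1),\qquad \mathcal B(\beta,T_2-\tfrac14)=\mathcal S^-(u',c')+(0,0,\Theta;0,0,0) \tag{13}$$
in the 24 unknowns $(u,\beta,T_1,T_2,c')$. If $\chi\Theta\in2\pi\mathbb Z$, they say that the three segments form one solution.

By Propositions 3 and 4, the equations converge in $C^1$ to a system that does not involve $u'$. Comparing components, that system is equivalent to (11), (12) and
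$$\beta=(u-W,\ v'-W,\ T_1u,\ W,\ I^+,\ T_1(w^+)^3).$$
This formula and (12) are explicit. So it suffices to study the six real equations (11) for $(u,v',T_1,T_2)$.

At $c=c_j$ we have $D=1$, $W=0$ and, by (4), $w^+=|u|$. Then (11) reduces by substitution to
$$u=1/T_1,\qquad v'=-1/T_2,\qquad 1/T_1=1/T_2,\qquad 2/T_1^2=\Theta. \tag{14}$$
This is a triangular system with invertible Jacobian. For $\Theta=2\lambda_j^2$ it gives $T_1=T_2=1/\lambda_j$. The resulting $\beta$ and $c'$ are the central values above, and the times in (13) lie inside the range of Proposition 4.

The implicit function theorem is uniform under $C^1$-small perturbations. It therefore solves (13) on a fixed neighborhood for all small $\epsilon$, and the solutions converge in $C^1$. This proves (10).

**No collision with $Q_1$.** The idea is that a traveler that hits $Q_1$ comes back along the same line, which reverses the sign of $L=x\times\dot x$. But Lemma 1(a) makes $L$ negative at both ends of the trip.

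If no choice of the neighborhood and of the bound on $\epsilon$ excludes collisions, then there is a sequence of colliding trips with $J=0$, $\;\epsilon\to0$ and $(c,\Theta)\to(c_j,2\lambda_j^2)$. All limits below are along this sequence. Let $t_-<t_+$ be the two junction times.

On the two encounter segments, at times at least $t'$ away from the encounters, (8) and (9) give
$$\dot L=O\big(\mu|x|^{-2}+|x\times d|\,\chi^{-3}\big).$$
The data $u,v',D,D'$ tend to real numbers and $W,W'\to0$. So Lemma 2 gives $x\times d=o(\chi^2)$, and $\int|\dot L|\,dt=o(1)$. By Step 2 of Proposition 3 and Lemma 1(a),
$$-C\le L(t_\pm)\le-\kappa. \tag{15}$$

On $[t_-,t_+]$, put $M=y\times\dot y$ and $\varsigma=\chi^{-1}+\sup|\sin\angle(y,d)|$. We have
$$y\times(F(x)-F(d))=(y\times d)\,(|d|^{-3}-|x|^{-3}).$$
Together with (8), (9) and $x-d=y$, this gives $|\dot M|\le C\varsigma|y|^2\chi^{-3}$.

The Kepler energy $E$ of $y$ stays near $\lambda_j^2/2$. Hence
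$$\tfrac12(|y|^2)^{\cdot\cdot}=2E+(1+\mu)/|y|+O(1/\chi)>0,$$
and $|y|$ increases as we move away from the collision in either time direction. Since $M=0$ at the collision, it follows that
$$|M|\le C\varsigma|y|^2\chi^{-2}.$$
The direction $y/|y|$ turns at the rate $M/|y|^2$. It is continuous through the collision, because $y=\zeta^2$ with $\zeta_s\ne0$ there. So its total change is $O(\varsigma/\chi)$. At $t_\pm$ this direction tends to $-1$, and $d/\chi\to1$ uniformly. Therefore $\varsigma\to0$. We conclude that $M=o(1)$ and that the direction of $y$ changes by $o(1/\chi)$.

Next,
$$0=J=\frac{1+\mu}2\,d_*\times\dot d_*+\frac{\mu}{1+\mu}\Big(M+(1+\mu)^{2/3}\,q\times\dot q\Big).$$
So $d_*\times\dot d_*=O(\mu)$, and the direction of $d_*$ also changes by $o(1/\chi)$. Thus $\psi=(d_*\times y)/(|d_*||y|)$ satisfies
$$\chi\psi(t_+)-\chi\psi(t_-)\to0.$$

At $t_\pm$, both $|y|$ and $|d_*|$ are comparable to $\chi$. So the nonradial components of $\dot y$ and $\dot d_*$ are $o(1/\chi)$. Expanding $L$ with $x=d_*+y/(1+\mu)$ gives
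$$L(t_\pm)=\frac{\psi}{1+\mu}\Big(|d_*|\,\frac{d|y|}{dt}-|y|\,\frac{d|d_*|}{dt}\Big)+o(1)=(\pm\lambda_j+o(1))\,\chi\psi(t_\pm)+o(1).$$
Since $L(t_\pm)$ are bounded, $L(t_+)+L(t_-)\to0$. This contradicts (15).

**Winding.** Throughout the trip $\operatorname{Re}(Q_2-Q_1)<0$. Outside a bounded time interval around the bounce, the tube estimates give $\operatorname{Re}y<0$. Inside that interval, $\zeta$ is $C^1$-close to the curve (2), with $\alpha_\pm$ near $i\sqrt{\lambda_j}$. So $\operatorname{Im}\zeta$ has positive derivative and passes through $0$, while $\zeta\ne0$. Hence $y=\zeta^2$ crosses the positive real axis exactly once, transversally. The traveler winds exactly once around $Q_1$. ∎

## 6. Iteration

### 6.1. Returning to the same neighborhoods

Given a value $\bar c=((\bar w,\bar\sigma),\bar v,\bar D,\bar W)$, *normalizing at $\bar c$* means the following change of units. (Bars in §6 are labels, not complex conjugates.) Apply the similarity that rotates by $-\arg\bar D$ and divides velocities by $\bar w$. Then replace $\chi$ by
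$$\chi'=\bar w^2|\bar D|\,\chi. \tag{16}$$
This takes encounter states to encounter states, and it takes $\bar c$ to a value with $w=D=1$.

For $c$ near $c_j$, put $\Theta_j(c)=2\Lambda_j(\sigma)^2$. Let $\Psi_j(c)$ be $\mathbf c_0(c,\Theta_j(c))$, normalized at itself. Then $\Psi_j(c_j)=c_{j+1}$.

**Lemma 6.** *There are arbitrarily small compact neighborhoods $N_j$ of $c_j$ with $\Psi_j(N_j)\subset\operatorname{int}N_{j+1}$ for all $j\in\mathbb Z/4$.*

*Proof.* We find the eigenvalues of the derivative of $\Psi_3\Psi_2\Psi_1\Psi_0$ at $c_0$. Each $\Psi_j$ takes values in the slice $\{w=D=1\}$, so we may restrict to this slice. There (4), (11) and (12) give a triangular structure.

- $W$ is rotated and divided by $w^+$. So $\{W=0\}$ is invariant, and the normal derivative is $1/\lambda_j$.
- On $\{W=0\}$, $u$ is positive and the new value of $v$ is $-u/w^+$. So $v$ becomes real, and $|v|^2-1$ is divided by $(w^+)^2$. Thus $\{W=0,\ v=-1\}$ is invariant, with normal eigenvalues $0$ and $\lambda_j^{-2}$.
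- On this last set, $u=\Lambda_j(\sigma)$ by (14), so $\Psi_j$ acts as $\gamma_j$.

By Lemma 1(b), the eigenvalues of the composition are $1/4$, $1/16$ and $0$. Let $N_0$ be a small ball in a norm in which the composition contracts. For $j=0,1,2$, let $N_{j+1}$ be a sufficiently slight enlargement of $\Psi_j(N_j)$. ∎

Fix the $N_j$ small. In particular, for $\bar c=\mathbf c_0(c,\Theta_j(c))$ with $c\in N_j$, we require
$$\bar w/\lambda_j,\ |\bar D|\in[0.99,\,1.01]. \tag{17}$$

### 6.2. Discs

Let $\mathbb D_j=\{|u-\lambda_j|\le\delta\}$, and let $\delta'>0$ be a further small constant. An *admissible disc* of type $j$ is a family of encounter states $(u,c(u))$, $u\in\mathbb D_j$, with a common $\chi$ and with $J=0$, where
$$c:\mathbb D_j\to N_j\ \text{ is }C^1,\qquad \|\partial_uc\|\le\delta'.$$

**Lemma 7.** *Let $\delta'$, and then $\epsilon$, be small enough. Take an admissible disc of type $j$, and choose which body is to travel after the next encounter. Then there are two admissible discs of type $j+1$, each in normalized units, and maps*
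$$\Phi_\pm:\mathbb D_{j+1}\to\operatorname{int}\mathbb D_j$$
*that are injective and $\frac12$-Lipschitz and have disjoint images. For each $u'\in\mathbb D_{j+1}$, one trip as in Proposition 5 carries the point $\Phi_\pm(u')$ of the old disc to the point $u'$ of the corresponding new disc.*

*Proof.* Put $\hat c=c(\lambda_j)$ and $\bar c=\mathbf c_0(\hat c,\Theta_j(\hat c))$. Let $\Theta_\pm$ be $\Theta_j(\hat c)\pm\delta'$, rounded up to a multiple of $2\pi/\chi$. For $|u'-2|\le3\delta$, solve
$$u=\mathbf u_\epsilon(c(u),\Theta_\pm,u').$$
Since $N_j$ and $\delta'$ are small, the right side is a uniform contraction of $\mathbb D_j$ into its interior. So there is a unique solution $u=\Phi_\pm(u')$, and it is $C^1$. By (10), $\partial_{u'}\mathbf u_\epsilon$ and $\partial_{u'}\mathbf c_\epsilon$ are $o(1)$. Hence both $\Phi_\pm$ and
$$c'(u')=\mathbf c_\epsilon\big(c(\Phi_\pm(u')),\Theta_\pm,u'\big)=\bar c+O(\delta')+o(1)$$
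have derivative $o(1)$.

Now normalize at $\bar c$. The range of $u'$ becomes a disc close to $\{|u'-\lambda_{j+1}|\le3\delta/\lambda_j\}$. It contains $\mathbb D_{j+1}$, and we restrict to that. The values of $c'$ become $\Psi_j(\hat c)+O(\delta')+o(1)$, which lie in $N_{j+1}$ by Lemma 6. Since $J$ is conserved, the new discs are admissible.

By (14), $\partial_\Theta\operatorname{Re}\mathbf u_0\ge\kappa$ near $(c_j,2\lambda_j^2)$. A common value $u$ of $\Phi_+$ and $\Phi_-$ would give $\mathbf u_0(c(u),\Theta_+)-\mathbf u_0(c(u),\Theta_-)=o(1)$. This is impossible for small $\epsilon$, so the images are disjoint.

Finally, suppose that two values of $u'$ have the same image under one of the maps. They then describe encounter states on one solution, at times differing by $o(\chi)$. By Proposition 3, each of these times is the unique minimum point of $|r|$ within $\chi/4$ of itself. So the times agree, and hence so do the states and the two values of $u'$. ∎

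## 7. Proof of the theorem

**The foliation.** Take $j=0$ and $\chi_0=\mu^{-2}$. Let $Q_4$ be the traveler both before and after this initial encounter. The map from data to encounter states has a smooth left inverse. So it is a diffeomorphism from an open subset of $\mathbb R^{11}$ onto an open subset of the hypersurface $\{r\cdot\dot r=0\}$. By Proposition 3, the flow is transverse to this hypersurface there.

Put $m=(1+2\mu)/(2+2\mu)$. In an encounter state, the relative motion of the light bodies has energy exactly $\frac\mu4|h^--g^-|^2$. The kinetic energy of their midpoint relative to $Q_2$ is $\frac{\mu}{4(1+2\mu)}|h^-+g^-|^2$. Adding the kinetic energy of $Q_1$ relative to the other three bodies and the remaining potential terms, we get
$$H=\tfrac m2|W|^2-\mu\mathcal H,\qquad \mathcal H\approx\tfrac12(w^2-|v|^2).$$
Likewise $J=m\chi_0\,D\times W+\mu\mathcal J$, where $\mathcal J$ is bounded in $C^1$. Neither $\mathcal H$ nor $\mathcal J$ depends on $W$.

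Fix an open ball $O$ of values of $(I,v,D)$ on whose closure $|v|<w$ and $(I,v,D,0)\in\operatorname{int}N_0$. The equations $H=J=0$ prescribe $|W|$, which is of order $\sqrt\mu$, and $D\times W$, which is $O(\mu^3)$. For small $\mu$ they have a unique solution with $D\cdot W>0$. This solution is a smooth function on $\mathbb D_0\times O$, of $C^1$ norm $O(\sqrt\mu)$.

So each point of $O$ defines an admissible disc. The interiors of these discs foliate a nine-dimensional cross-section to the flow in the ten-dimensional level set $\{H=J=0\}$. Let $U$ be a short flow box around this cross-section. Its leaves are the images of the open discs under the time-$t$ maps of the flow.

**The Cantor set.** Fix $\omega$ and a leaf. Number the encounters $0,1,2,\dots$, and apply Lemma 7 repeatedly, choosing $Q_{\omega_n}$ as the traveler after encounter $n\ge1$.

Along any sequence of choices of sign, let $\chi_n$ be the scale at step $n$. Let $s_n$ be the unit of velocity at step $n$, measured in the original units. By (16) and (17), and because $\lambda_0=2$,
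$$s_n\ge1,\qquad \chi_n\ge\chi_0,\qquad s_n\to\infty,\qquad \chi_n\to\infty.$$
Thus $\epsilon\le\mu+\mu^2$ at every step. There are only finitely many types and labelings, so a single bound $\mu<\mu_*$ suffices for all steps and all $\omega$.

Composing the maps $\Phi_\pm$ gives, at stage $n$, a family of $2^n$ disjoint nonempty compact subsets of the leaf. Each has diameter at most $2^{1-n}\delta$ in the coordinate $u$, and each contains two sets of the next stage. The points that belong to every stage form a Cantor set $\mathcal K_\omega$.

**Its points lie in $\Sigma_\omega$.** The solution through a point of $\mathcal K_\omega$ makes infinitely many collision-free trips. Let $t_n$ be the time of encounter $n+1$. In the original units, trip $n$ lasts $O(\chi_n/s_n^3)$. By (16) and (17), the ratio $\chi_n/s_n^3$ is multiplied by less than $0.6$ every two steps. Hence $t^*<\infty$.

In the units of each step, the captive stays within distance 3 of $Q_2$, since $|q|\le2/w^2$ and $w>0.9$. Near an encounter the same bound holds for both light bodies, by convergence to the model. The unit of length is $s_n^{-2}\le1$, so these bounds also hold in the original units.

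Let $\mathcal I=\sum m_i|Q_i|^2$. Since $H=0$, the Lagrange–Jacobi identity reads
$$\ddot{\mathcal I}=\sum m_i|\dot Q_i|^2 .$$
At the initial encounter, $\dot{\mathcal I}=2m\chi_0\,D\cdot W+O(\mu)>0$. So $\mathcal I$ increases from then on.

In the units of step $n$, we have $|\dot x|\ge\frac12$ from time $\chi_n/8$ to time $\chi_n/4$ after the encounter. On that interval $\ddot{\mathcal I}\ge\kappa\mu$. During the trip, $\mathcal I$ therefore grows by at least $\kappa\mu\chi_n^2$, starting from a value $O(\chi_n^2)$. So every trip multiplies $\mathcal I$ by at least $1+\kappa\mu$, and $\mathcal I\to\infty$.

At the times $t_n$, the bodies $Q_3,Q_4$ are within 3 of $Q_2$, and the center of mass is at $0$. It follows that $|Q_i(t_n)|\to\infty$ for all four bodies. Also $\mathcal I\ge\kappa\chi_0^2$ throughout, so at each bounce the traveler is far outside the 3-neighborhood of $Q_2$. It winds once around $Q_1$ by Proposition 5.

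It remains to treat the velocities. Work in the units of step $n$, on a fixed long time interval centered at the bounce. On this interval, each of $\dot y$ and $\dot q$ takes two values that differ by at least 1. The centers of mass of the two pairs are $\pm d_*/2$, and by (8) their velocities change by $O(\chi_n^{-2})$. The velocity of each body is that of the center of its pair plus a multiple of $\dot y$ or $\dot q$, with a fixed coefficient of modulus at least $\mu/2$. So for large $n$, each body has speed at least $\mu/8$ at some moment. In the original units this is $\mu s_n/8$, which tends to infinity.

Hence $\mathcal K_\omega\subset\Sigma_\omega$, and the theorem is proved. ∎

**The full intersection $\Sigma_\omega\cap S$ is not closed.** This justifies the reading of the theorem given in §1. Let $k$ be a symbol that occurs infinitely often in $\omega$, and let $\omega'$ be the constant sequence $7-k$. Let $\omega^{(n)}$ consist of $n$ copies of $7-k$ followed by $\omega$. The definition imposes nothing before $t_0$, so $\mathcal K_{\omega^{(n)}}\subset\Sigma_\omega$.

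The constructions for $\omega^{(n)}$ and $\omega'$ agree up to stage $n$. So every point of $\mathcal K_{\omega'}$ is a limit of points of $\Sigma_\omega\cap S$. But on the solution through such a point, $Q_k$ eventually stays within $\varepsilon_0$ of $Q_2$. That point is therefore not in $\Sigma_\omega$.
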